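# Freezing of hard cubes on high-dimensional lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random packings of $\mathbb Z^d$ by cubes of side two. Simulations in three dimensions predict a sublattice phase, in which translation symmetry is broken along every axis. We prove that this phase exists in all sufficiently high dimensions, and we locate its onset. Write the activity as $\zeta3^{-d}$. If $\zeta>3e^3$ and $d$ is large, every periodic extremal Gibbs measure is ordered in all $d$ directions, and at least $2^d$ ergodic phases coexist. If $\zeta<3e^3$, the sublattice densities agree on average, up to a relative error exponentially small in $d$. We also express the limiting pressure, for every $\zeta$, by a variational problem in one Gaussian variable. It has a continuous transition at $3e^3$, as Kirkpatrick's theory of hard hypercubes suggests.

## 1. Introduction

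Hard particles can crystallize for purely entropic reasons, and parallel cubes are a standard model of this effect. Call $\eta\subset\mathbb Z^d$ a *packing* if distinct points of $\eta$ are at $\ell^\infty$ distance at least $2$. Equivalently, the cubes of side two centered at these points have disjoint interiors. On the torus $\Lambda=(\mathbb Z/L\mathbb Z)^d$, the hard cube model at activity $z$ gives a packing the probability

$$P_L(\eta)=z^{|\eta|}/Z_L. \tag{1.1}$$

The parities of the coordinates divide $\mathbb Z^d$ into $2^d$ sublattices. In a *sublattice phase*, the cubes prefer one parity in each coordinate direction. Vigneshwar et al. [19] observed such a phase numerically for $d=3$, and the prediction is discussed by Hadas and Peled [8, Section 10.2]. We know of no earlier proof that it exists in any dimension. The difficulty is that columns of cubes slide freely at close packing. The sublattice phase is therefore expected only at intermediate activities, where there is no ground state to expand around.

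Here is what happens in high dimensions. Put $z=\zeta3^{-d}$, define $\rho$ by $\rho e^\rho=\zeta$, and let

$$p_d(\zeta)=\lim_{L\to\infty}(3/L)^d\log Z_L,\qquad \zeta_c=3e^3 .$$

Theorem 6.1 will show that

$$\lim_{d\to\infty}p_d(\zeta)=\rho+\rho^2/2\quad\text{if and only if}\quad\zeta\le\zeta_c. \tag{1.2}$$

The expression $\rho+\rho^2/2$ is the second virial approximation to the pressure of a fluid. Theorem 3.1 shows that its failure reflects a true phase transition: for each $\zeta>\zeta_c$, the model is in a sublattice phase in every large finite dimension. Freezing begins when the cubes fill a fraction of about $3(2/3)^d$ of space.

Section 2 reviews earlier work and the tools we quote. The results are stated in Sections 3 to 6 and proved in Section 7. Section 3 contains the main theorem. Section 4 reduces the model, with an exponentially small error, to a variational problem on $\{-1,1\}^d$. Section 5 determines when that problem has a constant solution, and shows that otherwise all coordinates order together. Section 6 passes to the limit $d\to\infty$.

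The method needs large $d$, so the case $d=3$ remains open. Below $\zeta_c$ we show that any order is exponentially small, but we do not prove uniqueness of the Gibbs measure.

## 2. Background

Throughout, $\langle f\rangle$ is the average of a function on a finite set and $\langle f,g\rangle=\langle fg\rangle$. We write $\|f\|_p=\langle|f|^p\rangle^{1/p}$ for $p>0$. The letters $C,c$ denote positive constants that depend only on $\zeta$.

### 2.1. Hard cubes and related lattice gases

Lattice particles that tile space without sliding crystallize at high activity; see Jauslin and Lebowitz [10]. Cubes fall outside this theory. For $d=2$, Hadas and Peled [8] proved that (1.1) has *columnar* order at high activity, with translation symmetry preserved along one axis. They conjecture the same for all $d$. The simulations in [19] show disordered, layered, sublattice and columnar phases, in that order, as the density increases.

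For the nearest-neighbor hard-core model on $\mathbb Z^d$, the location of the transition for large $d$ was studied by Galvin and Kahn [6] and by Hadas and Peled [9]. Keevash [12] recently showed that it agrees asymptotically with the uniqueness bound of Weitz [20]. For cubes, Weitz's bound gives uniqueness when $\zeta<e$. Our threshold is larger by the factor $3e^2$.

In physics, high-dimensional hard particles are treated by truncating the virial series, following Frisch, Rivier and Wyler [4]. Kirkpatrick [13] argued on this basis that parallel hypercubes in the continuum freeze continuously into a hypercubic crystal. Lattice hypercubes are studied by density functional methods in [14]. Such arguments locate a linear instability of the fluid. A proof must also control the truncation and exclude an earlier first order transition. We do this for (1.1); the continuum model is not treated here.

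Jenssen, Perkins, Potukuchi and Simkin [11] proved a variational formula for hard-core models at activities of order one over the degree, assuming that all codegrees are small. They also describe independent work of Kwan and Pham. The assumption fails here, since two sites can share about two thirds of their neighbors. We also need an exponentially small error and a nonlinear perturbation, so we prove our own version. It has the same two steps as [11]: reveal a few particles for the upper bound, and run a guided greedy process for the lower bound. The revealing process is a form of the negative-fields localization of Chen and Eldan [3].

### 2.2. The noise operator

Let $\Omega_d=\{-1,1\}^d$. Let $T$ be the Markov operator that flips each coordinate independently with probability $2/3$. It is symmetric, has positive entries, and multiplies a product of $k$ distinct coordinates by $(-1/3)^k$.

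Given $i$, write $f=F+s_iD_if$, where $F$ and $D_if$ do not depend on $s_i$. If $T'$ denotes the same operator in the remaining coordinates, then

$$\langle f,Tf\rangle=\langle F,T'F\rangle-\tfrac13\langle D_if,T'D_if\rangle. \tag{2.1}$$

We use the Poincaré inequality $\operatorname{Var}f\le\sum_i\|D_if\|_2^2$ and Bonami's inequality $\|Tf\|_2\le\|f\|_{10/9}$; see [18]. We also use Borell's reverse hypercontractive inequality [1, 17]:

$$\langle g,Th\rangle\ge\|g\|_{2/3}\|h\|_{2/3}\qquad(g,h\ge0). \tag{2.2}$$

The last two inequalities are usually stated for correlation $+1/3$. Composing one function with $s\mapsto-s$ changes the sign.

Let $X,X'$ be standard Gaussian variables with correlation $-1/3$, and define $x_\alpha$ by $P(X\ge x_\alpha)=\alpha$. We need the Majority is Stablest theorem [16] in its two-function form [15, Theorem 1.14]. It states that if $g,h:\Omega_d\to[0,1]$, then

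$$\langle g,Th\rangle\ge P\big(X\ge x_{\langle g\rangle},\,X'\ge x_{\langle h\rangle}\big)-o(1). \tag{2.3}$$

The error tends to zero, uniformly in $d$, as $\max_i(\|D_ig\|_2+\|D_ih\|_2)\to0$.

### 2.3. Gibbs measures and the chessboard estimate

Gibbs measures on $\mathbb Z^d$ are defined by the usual DLR conditions. Call one *even* if it is invariant under $(2\mathbb Z)^d$, and *ergodic* if it is also ergodic under this group. Limit points of $P_L$ are even Gibbs measures, and their ergodic components are again Gibbs measures [7, Chapter 14]. So ergodic Gibbs measures exist.

Let $V=\{1,\dots,L-1\}^d$. For every Gibbs measure $\mu$ and every nonnegative function $R$ of $\eta\cap V$,

$$E_\mu R\le e^{O(L^{d-1})}E_LR, \tag{2.4}$$

with $d$ and $z$ fixed. To see this, let $Z^\circ$ be the partition function of $\{2,\dots,L-2\}^d$. A packing $\xi$ of $V$ has probability at most $z^{|\xi|}/Z^\circ$ under $\mu$, and at least $z^{|\xi|}/Z_L$ under $P_L$. Moreover $Z_L\le(1+z)^{3dL^{d-1}}Z^\circ$.

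The measure $P_L$ is reflection positive in coordinate hyperplanes through sites, because the two halves of the torus are independent given the configuration on their common boundary. This yields the chessboard estimate [5]. Suppose the torus is tiled by $n$ translates of a closed lattice box, with an even number in each direction and with adjacent boxes sharing a face. Attach to each box $D$ an event $A_D$ determined by $\eta\cap D$, in such a way that reflections in the faces carry these events to one another. Then for every set $S$ of boxes,

$$P_L\Big(\bigcap_{D\in S}A_D\Big)\le P_L\Big(\bigcap_{\text{all }D}A_D\Big)^{|S|/n}. \tag{2.5}$$

## 3. The main result

The parity of $x\in\mathbb Z^d$ is the vector $s\in\Omega_d$ with $s_i=(-1)^{x_i}$. For an even Gibbs measure $\mu$, define

$$f_\mu(s)=3^d\mu(x\in\eta),\qquad M_i(\mu)=\langle s_if_\mu\rangle,$$

where $x$ is any site of parity $s$. Thus $M_i$ measures the preference for even over odd layers in direction $i$. Up to normalization, $(M_1,\dots,M_d)$ is the order parameter used in [19]. In the sublattice phase all its components are nonzero.

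**Theorem 3.1.** *Consider the hard cube model at activity $\zeta3^{-d}$, with $\zeta$ fixed and $d$ sufficiently large.*

*(a) If $\zeta<\zeta_c$, then every even Gibbs measure satisfies*

$$\|f_\mu-\rho\|_1\le C(3/4)^{d/10}.$$

*In particular, every $|M_i(\mu)|$ obeys the same bound.*

*(b) If $\zeta>\zeta_c$, then every ergodic Gibbs measure satisfies*

$$|M_i(\mu)|\ge d^{-7}\qquad\text{for all }i=1,\dots,d.$$

*Its $2^d$ translates are distinct and realize all sign patterns of $(M_1,\dots,M_d)$.*

Part (b) also rules out competing periodic phases. Averaging a periodic extremal Gibbs measure over $(2\mathbb Z)^d$ gives an ergodic one. If the original measure were invariant under the unit translation $e_i$, the average would have $M_i=0$. So in the setting of (b) there are no fluid, layered or columnar phases. We have not tried to optimize the exponent $7$.

## 4. A variational formula

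Assume from now on that $16$ divides $L$. Put $\Delta=3^d$ and $N=L^d/\Delta$. For a function $f$ on $\Lambda$, let $Kf(x)$ be its average over $x+\{-1,0,1\}^d$. For $f\ge0$ define

$$\Phi(f)=\big\langle f\log(f/\zeta)-f\big\rangle+\tfrac12\langle f,Kf\rangle. \tag{4.1}$$

We identify functions on $\Omega_d$ with functions on $\Lambda$ that depend only on parity. On these functions $K=T$. Let

$$\phi_d=\min\{\Phi(f):f:\Omega_d\to[0,\infty)\}.$$

The sequence $\phi_d$ is nonincreasing and bounded below by $-\zeta$.

Nothing is lost by restricting to such functions. For general $f$ on $\Lambda$, let $f^x$ be its restriction to the *unit cube* $x+\{0,1\}^d$, regarded as a function on $\Omega_d$ through parity. Then

$$\Phi(f)=L^{-d}\sum_{x\in\Lambda}\Phi(f^x). \tag{4.2}$$

Indeed, choose a uniform unit cube and a uniform corner $y$, and obtain a second corner $y'$ by applying $T$. Then $y$ is uniform on $\Lambda$, and $y'-y$ is independent of $y$ and uniform on $\{-1,0,1\}^d$. In particular, the *excess* $\mathcal E(f)=\Phi(f)-\phi_d$ is nonnegative.

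Cover $\Lambda$ by the *cells* $B=4u+\{0,\dots,4\}^d$. Let $w_B(y)$ be the fraction of the $2^d$ unit cubes containing $y$ that lie in $B$. Then $\sum_Bw_B=1$ and $\sum_yw_B(y)=4^d$. Given $\chi:\Lambda\to[-1,1]$, put

$$Y_B(f)=4^{-d}\sum_yw_B(y)\chi(y)f(y). \tag{4.3}$$

Call a functional $H$ *admissible* if, for some such $\chi$, the difference $|H(f)-H(g)|$ is always at most the average over cells of $|Y_B(f)-Y_B(g)|$.

**Theorem 4.1.** *Let $\tau=(3/4)^{d/5}$, and suppose $\tau\le1/2$. Then $|N^{-1}\log Z_L+\phi_d|\le C\tau$. Moreover, for every admissible $H$,*

$$\frac1N\log E_L\,e^{NH(\Delta1_\eta)}\le\max_{0\le f\le e\zeta}\big(H(f)-\mathcal E(f)\big)+C\tau. \tag{4.4}$$

The rate matters. The barriers that we find between the $2^d$ phases are only polynomially large in $1/d$, and an error $o(1)$ would not resolve them.

## 5. The Euler–Lagrange equation and symmetry breaking

The functional $\Phi$ is coercive, and $r\log r$ has slope $-\infty$ at zero. Hence minimizers on $\Omega_d$ exist, are positive, and solve

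$$f=\zeta e^{-Tf}. \tag{5.1}$$

In particular $\zeta e^{-\zeta}\le f\le\zeta$. The best constant function is $\rho$, and $\Phi(\rho)=-\rho-\rho^2/2$.

A contraction estimate for the Euler–Lagrange equation is a standard way to show that optimizers are constant; see [2, Theorem 6.2] for exponential random graphs. A plain supremum-norm estimate applies to (5.1) only for small $\zeta$. We use a weighted estimate, which reaches the exact threshold.

**Theorem 5.1.** *Let $d\ge1$. If $\zeta\le\zeta_c$, then the constant $\rho$ is the only minimizer on $\Omega_d$. If $\zeta>\zeta_c$, then $\phi_d\le\phi_1<\Phi(\rho)$. For $\zeta_c<\zeta\le2\zeta_c$, every minimizer satisfies $|\langle f\rangle-3|\le C(\zeta-\zeta_c)^{1/2}$, with $C$ an absolute constant.*

This leaves open how many directions are ordered above the threshold. The next result shows that order in one direction makes it profitable to order any unused direction as well.

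**Theorem 5.2.** *For every $\zeta$ and every minimizer $f$ on $\Omega_d$,*

$$\phi_d-\phi_{d+1}\ge c\max_i\|D_if\|_2^{12}.$$

*If $\zeta>\zeta_c$, then $\phi_d-\phi_{d+1}\ge cd^{-6}$.*

It follows that the near-minimizers fall into $2^d$ separated families.

**Theorem 5.3.** *Let $\zeta>\zeta_c$ and let $d$ be large. If $f:\Omega_d\to[0,e\zeta]$ satisfies $\mathcal E(f)\le d^{-19}$, then $|\langle s_if\rangle|\ge4d^{-7}$ for every $i$.*

## 6. The equation of state

Since $\phi_d$ converges, Theorem 5.2 also shows that each single coordinate has little influence on a minimizer when $d$ is large. This leads to a Gaussian limit. Recall that $X,X'$ are standard Gaussian variables with correlation $-1/3$.

**Theorem 6.1.** *For every $\zeta>0$, the pressure $p_d(\zeta)$ converges as $d\to\infty$ to*

$$p(\zeta)=\sup_g\ E\Big[g(X)-g(X)\log\frac{g(X)}\zeta-\frac12g(X)g(X')\Big], \tag{6.1}$$

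*where $g$ ranges over bounded measurable functions from $\mathbb R$ to $[0,\infty)$. We have $p=\rho+\rho^2/2$ for $\zeta\le\zeta_c$, and $p>\rho+\rho^2/2$ for $\zeta>\zeta_c$. At $\zeta_c$ the function $p$ is differentiable but not analytic.*

Thus the limiting density has no jump at the freezing point.

## 7. Proofs

**Proof of Theorem 4.1.** *Upper bound.* Put $w(\xi)=z^{|\xi|}e^{NH(\Delta1_\xi)}$ if $\xi$ is a packing, and $w(\xi)=0$ otherwise. Let $Z_H=\sum_\xi w(\xi)$. By admissibility, adding one point changes $NH$ by at most $1$. Hence $w(\xi\cup\{x\})\le ez\,w(\xi)$ for $x\notin\xi$.

Sample $\eta$ from $w/Z_H$, and give its points independent uniform arrival times in $[0,1]$. Let $\eta_t$ be the set of points that have arrived by time $t$, and let $\mathcal F_t$ be the history up to that time. Let $U_t$ be the set of sites at distance at least $2$ from $\eta_t$. Define

$$W_t(\xi)=\sum_{S\subset\Lambda\setminus\xi}(1-t)^{|S|}w(\xi\cup S).$$

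Given $\mathcal F_t$, the probability that $\eta\setminus\eta_t=S$ is proportional to $(1-t)^{|S|}w(\eta_t\cup S)$. So a site $x\notin\eta_t$ arrives at rate $f_t(x)/\Delta$, where

$$f_t(x)=\Delta\,W_t(\eta_t\cup\{x\})/W_t(\eta_t).$$

Set $f_t=0$ on $\eta_t$. Then $0\le f_t\le e\zeta$, and $f_t$ is positive exactly on $U_t$. Also $P(x\in\eta)=f_0(x)/\Delta\le e\zeta/\Delta$.

Since $\partial_tW_t(\xi)=-\sum_{x\notin\xi}W_t(\xi\cup\{x\})$, we have

$$\frac d{dt}E\log W_t(\eta_t)=N\,E\big\langle f_t\log(f_t/\Delta)-f_t\big\rangle.$$

Now $W_0(\emptyset)=Z_H$, $W_1=w$, and $E|\eta|=N\int_0^1E\langle f_t\rangle dt$. Integrating gives

$$\frac1N\log Z_H=E\,H(\Delta1_\eta)-\int_0^1E\big\langle f_t\log(f_t/\zeta)-f_t\big\rangle\,dt. \tag{7.1}$$

Put $f=f_\tau$, and let $\tau\le t\le1-\tau$. We show next that local averages of $f_t$ are close to those of $f$. Let

$$A_t=\Delta1_{\eta\setminus\eta_t}/(1-t),\qquad \hat f=\Delta1_{\eta_\tau}/\tau.$$

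Then $f_t=E[A_t\mid\mathcal F_t]$ and $f=E[A_t\mid\mathcal F_\tau]$. Suppose that $\psi$ satisfies $\Delta\sum_x\psi(x)^2\le\tau^5$, and write $\psi\cdot g=\sum_x\psi(x)g(x)$. Given $\eta$, the variable $\psi\cdot(A_t-\hat f)$ is a sum of independent centered terms, with variance

$$\Delta^2\Big(\frac1\tau+\frac1{1-t}\Big)\sum_{x\in\eta}\psi(x)^2.$$

Its second moment is therefore at most $C\tau^4$. Since $\hat f$ is $\mathcal F_\tau$-measurable and conditional expectations are orthogonal projections,

$$E(\psi\cdot(f_t-f))^2\le E(\psi\cdot(A_t-f))^2\le E(\psi\cdot(A_t-\hat f))^2\le C\tau^4. \tag{7.2}$$

The identity $\Delta1_\eta=A_\tau+\tau(\hat f-A_\tau)$ then gives $E(\psi\cdot(\Delta1_\eta-f))^2\le C\tau^4$.

We make two choices of $\psi$. For $\psi=4^{-d}w_B\chi$ we have $\Delta\sum\psi^2\le(3/4)^d=\tau^5$. Hence

$$E|H(\Delta1_\eta)-H(f)|\le C\tau^2. \tag{7.3}$$

A row of $K^2$ is a $d$-fold product of the vector $(1,2,3,2,1)/9$, so

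$$\Delta\sum_yK^2(x,y)^2=(19/27)^d\le\tau^5. \tag{7.4}$$

Thus (7.2) gives $E\|K^2(f_t-f)\|_2^2\le C\tau^4$. Since $\|Kv\|_2^2\le\|v\|_2\|K^2v\|_2$, we obtain

$$E\|K(f_t-f)\|_2\le C\tau. \tag{7.5}$$

Define $g_t=fe^{(t-\tau)Kf}1_{U_t}$. This function is bounded by $C$, and $g_\tau=f$. A site $x$ leaves $U_t$ at rate $Kf_t(x)$, so

$$\frac d{dt}E\langle g_t\rangle=E\langle g_t,K(f-f_t)\rangle\le C\tau.$$

The inequality $f_t\log(f_t/g_t)\ge f_t-g_t$ on $U_t$, together with $E[f_t\mid\mathcal F_\tau]=f$, now gives

$$E\big\langle f_t\log(f_t/\zeta)-f_t\big\rangle\ge E\big\langle f\log(f/\zeta)-f\big\rangle+(t-\tau)E\langle f,Kf\rangle-C\tau.$$

Insert this and (7.3) into (7.1). Times outside $[\tau,1-\tau]$ contribute $O(\tau)$. The result is

$$N^{-1}\log Z_H\le E\big[H(f)-\Phi(f)\big]+C\tau. \tag{7.6}$$

*Lower bound.* Take $H=0$, and now let $f$ be a minimizer on $\Omega_d$, so that $f=\zeta e^{-Kf}$ on $\Lambda$. Run a new process from the empty set, in which $x$ arrives at rate $g_t(x)/\Delta$, with

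$$g_t=fe^{tKf}1_{U_t}\le\zeta.$$

Differentiate $E\log W_t(\eta_t)$ along this process. Using $\alpha\log r-r\le\alpha\log\alpha-\alpha$, the computation that gave (7.1) gives

$$\frac1N\log Z_L\ge-\int_0^1E\big\langle g_t\log(g_t/\zeta)-g_t\big\rangle dt=\int_0^1E\big\langle Kg_t,\,1+(1-t)f\big\rangle dt. \tag{7.7}$$

We have

$$g_t-f=\int_0^tg_u\,K(f-g_u)\,du+\mathcal M_t,$$

where $\mathcal M$ is a martingale. An arrival at $y$ changes $Kg_t$ pointwise by at most $\zeta\Delta K^2(\cdot,y)$. By (7.4), this jump has squared norm at most $\zeta^2\tau^5/N$. The total arrival rate is at most $\zeta N$, so $E\|K\mathcal M_t\|_2^2\le\zeta^3\tau^5$. Gronwall's inequality yields $E\|K(g_t-f)\|_2^2\le C\tau^5$.

The right side of (7.7) is therefore at least $\langle f\rangle+\frac12\langle f,Kf\rangle-C\tau=-\phi_d-C\tau$. Together with (7.6) and (4.2), this proves both assertions. ∎

**Proof of Theorem 5.1.** Let $J(r)=r\log r-r+1$. For any function $r\ge0$, expansion gives

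$$\Phi(\rho r)-\Phi(\rho)=\rho\langle J(r)\rangle+\tfrac12\rho^2\langle r-1,T(r-1)\rangle. \tag{7.8}$$

For $r=1+\varepsilon s_1$, this equals $\frac12\rho(1-\rho/3)\varepsilon^2+O(\varepsilon^4)$. Thus $\phi_1<\Phi(\rho)$ when $\rho>3$, that is, when $\zeta>\zeta_c$.

Now let $\zeta$ be arbitrary, and suppose that a minimizer $f$ depends on $s_i$. Write $f=F(1+s_ib)$, where $F$ and $b$ do not depend on $s_i$. Replacing $b$ by $|b|$ preserves the first term of (4.1), and by (2.1) it does not increase the second. It also preserves $\langle f\rangle$ and $\|D_if\|_2$. We may therefore assume that $b\ge0$.

Put $a=\operatorname{artanh}b$ and $\sigma=\frac13T'F$. Take logarithms in (5.1), and separate the parts that are odd and even in $s_i$. This gives

$$a=\tfrac13T'(Fb),\qquad F=\zeta e^{-3\sigma}\cosh a. \tag{7.9}$$

In particular $0<a\le\sigma$ everywhere.

We claim that $0<a\le\sigma$ implies

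$$(\sigma e^{1-\sigma})^2\cosh a<(a\coth a)^4. \tag{7.10}$$

If $a\le1$, the left side is at most $\cosh a<1+a^2$, while $a\coth a\ge1+a^2/4$. If $a\ge1$, then $\sigma e^{1-\sigma}\le ae^{1-a}$ and $\cosh a\le e^{a-1}\cosh1$. The left side is then at most $a^2e^{1-a}\cosh1\le(4/e)\cosh1<2.3$, while the right side is at least $\coth^41>2.9$. This proves the claim.

Multiply the first equation in (7.9) by $F^{3/4}$ and average. Jensen's inequality gives $T'(F^{3/4})\le(3\sigma)^{3/4}$. Using the second equation and then (7.10), we get

$$\begin{aligned}\langle F^{3/4}a\rangle&=\tfrac13\langle Fb,T'(F^{3/4})\rangle\\&\le\Big\langle F^{3/4}b\,\Big[\frac\zeta{\zeta_c}(\sigma e^{1-\sigma})^3\cosh a\Big]^{1/4}\Big\rangle\\&<\Big(\frac\zeta{\zeta_c}\Big)^{1/4}\big\langle F^{3/4}a\,(\sigma e^{1-\sigma})^{1/4}\big\rangle.\end{aligned} \tag{7.11}$$

Since $\sigma e^{1-\sigma}\le1$, this forces $\zeta>\zeta_c$. So all minimizers are constant when $\zeta\le\zeta_c$.

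Finally let $\zeta_c<\zeta\le2\zeta_c$. No minimizer is constant, so (7.11) applies. The functions $F$ and $\sigma$ lie between positive absolute constants, and hence $(\sigma e^{1-\sigma})^{1/4}\le1-c(\sigma-1)^2$. From (7.11) and (7.9),

$$\langle a,(\sigma-1)^2\rangle\le C(\zeta-\zeta_c)\langle a\rangle\le C(\zeta-\zeta_c)\|b\|_2.$$

By (7.9) and (2.2), the left side is at least $c\|b\|_{2/3}\|\sigma-1\|_{4/3}^2$. The inequalities of Bonami and Hölder give

$$\|b\|_2\le\|a\|_2\le C\|b\|_{10/9}\le C\|b\|_{2/3}^{2/5}\|b\|_2^{3/5},$$

so that $\|b\|_2\le C\|b\|_{2/3}$. Therefore $\|\sigma-1\|_1^2\le C(\zeta-\zeta_c)$. Since $\langle f\rangle=3\langle\sigma\rangle$, the last assertion follows. ∎

**Proof of Theorem 5.2.** Fix $i$. As above, write $f=F(1+s_ib)$ with $b\ge0$, so that (7.9) holds. For $0\le\varepsilon\le1$, consider the function $\tilde f=f(1+\varepsilon s_{d+1}b)$ on $\Omega_{d+1}$.

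For $|r|\le1$ we have $\frac12(J(1+r)+J(1-r))\le r^2/2+r^4$. So passing from $f$ to $\tilde f$ increases the first term of (4.1) by at most

$$\tfrac12\varepsilon^2\langle Fb^2\rangle+\zeta\varepsilon^4.$$

By (2.1), the second term decreases by $\frac16\varepsilon^2\langle v,Tv\rangle$, where $v=bf=Fb+s_iFb^2$. Using $b(y)b(y')\le\frac12(b(y)^2+b(y')^2)$ and (7.9), we find

$$\begin{aligned}\langle v,Tv\rangle&=\langle Fb,T'(Fb)\rangle-\tfrac13\langle Fb^2,T'(Fb^2)\rangle\\&\ge\big\langle Fb(1-b^2/3),\,T'(Fb)\big\rangle=3\big\langle Fba(1-b^2/3)\big\rangle.\end{aligned}$$

Since $a\ge b+b^3/3+b^5/5$, we have $a(1-b^2/3)\ge b+b^5/45$. With $R=\langle Fb^6\rangle$, it follows that

$$\phi_d-\phi_{d+1}\ge\Phi(f)-\Phi(\tilde f)\ge\varepsilon^2R/90-\zeta\varepsilon^4.$$

Choose $\varepsilon^2=R/(180\zeta)$, and note that $R\ge\zeta^{-5}\|D_if\|_2^6$. This proves the first assertion.

Convexity of $r\log r$ and the spectrum of $T$ give $\Phi(f)\ge\Phi(\langle f\rangle)-\frac16\operatorname{Var}f$. If $\zeta>\zeta_c$, then $\operatorname{Var}f\ge6(\Phi(\rho)-\phi_1)>0$. By the Poincaré inequality, $\|D_if\|_2^2\ge c/d$ for some $i$. The second assertion follows. ∎

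**Proof of Theorem 5.3.** Write $f=F+s_iv$ with $v=D_if$, so that $\langle s_if\rangle=\langle v\rangle$. Convexity and (2.1) give $\Phi(f)\ge\phi_{d-1}-\frac16\|v\|_2^2$. By Theorem 5.2, $\|v\|_2^2\ge cd^{-6}$. Since $v$ is bounded, $\langle|v|\rangle\ge cd^{-6}$.

Let $v_+$ and $v_-$ be the positive and negative parts of $v$. Replacing $v$ by $|v|$ lowers $\Phi$ by exactly $\frac23\langle v_+,T'v_-\rangle$. Hence, by (2.2) and boundedness,

$$\tfrac32d^{-19}\ge\langle v_+,T'v_-\rangle\ge c\big(\langle v_+\rangle\langle v_-\rangle\big)^{3/2}.$$

If both $\langle v_+\rangle$ and $\langle v_-\rangle$ were at least $\langle|v|\rangle/4$, the right side would be at least $cd^{-18}$. This is impossible for large $d$. Therefore $|\langle v\rangle|\ge\langle|v|\rangle/2\ge4d^{-7}$. ∎

The proof of the main theorem needs one more fact: the order parameter cannot change cheaply between adjacent unit cubes.

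**Lemma 7.1.** *Let $f:\Lambda\to[0,e\zeta]$, fix $i$, and put $m(x)=\langle s_if^x\rangle$. Then for every $j$,*

$$\|m(\cdot+e_j)-m\|_1\le C\mathcal E(f)^{1/2}.$$

**Proof.** We first show that every $h:\Omega_d\to[0,e\zeta]$ satisfies

$$\|h-\zeta e^{-Th}\|_2^2\le C\mathcal E(h). \tag{7.12}$$

Let $g=\zeta e^{-Th}$ and $\Psi(k)=\langle k\log(k/g)-k\rangle$. Then

$$\Phi(k)-\Phi(h)=\Psi(k)-\Psi(h)+\tfrac12\langle k-h,T(k-h)\rangle.$$

The functional $\Psi$ is convex, and $\Psi(h)-\Psi(g)=\langle gJ(h/g)\rangle\ge c\|h-g\|_2^2$. Taking $k=h+\varepsilon(g-h)$ gives

$$-\mathcal E(h)\le(-c\varepsilon+\varepsilon^2/2)\|h-g\|_2^2.$$

A small constant $\varepsilon$ yields (7.12).

Now let $h=f^x$ and $h'=f^{x+e_j}$. These functions agree on the half of $\Omega_d$ that corresponds to the common face of the two unit cubes. Let $v$ be their difference on the other half, viewed as a function of the coordinates other than $j$. On the common half, $Th-Th'=\frac23T'v$. Apply (7.12) to $h$ and $h'$ on that half. Since $Th$ and $Th'$ are bounded, we get

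$$\|T'v\|_2^2\le C(\mathcal E(h)+\mathcal E(h')).$$

The difference $|m(x+e_j)-m(x)|$ equals $\frac12|\langle v\rangle|$ if $i=j$, and $\frac12|\langle s_iv\rangle|$ otherwise. In both cases it is at most $\frac32\|T'v\|_2$. Average over $x$, and use Jensen's inequality and (4.2). ∎

**Proof of Theorem 3.1(a).** By Theorem 5.1, the right side of (7.8) is nonnegative when $\rho=3$. That is,

$$\langle r-1,T(r-1)\rangle\ge-\tfrac23\langle J(r)\rangle$$

for all $r\ge0$ on $\Omega_d$. For $\rho<3$, equations (7.8) and (4.2) now show that every $f:\Lambda\to[0,e\zeta]$ satisfies

$$\mathcal E(f)\ge\rho(1-\rho/3)\langle J(f/\rho)\rangle\ge c\|f-\rho\|_2^2.$$

Let $\chi=\tau^{1/2}\operatorname{sign}(f_\mu-\rho)$. The functional $H(f)=\langle\chi,f-\rho\rangle$ is admissible, and $H(f)-\mathcal E(f)\le C\tau$. By Jensen's inequality, (2.4) and (4.4),

$$\tau^{1/2}\|f_\mu-\rho\|_1=H(f_\mu)\le\limsup_{L\to\infty}\frac1N\log E_Le^{NH(\Delta1_\eta)}\le C\tau.$$

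This is the stated bound. ∎

**Proof of Theorem 3.1(b).** Fix $i$, put $\delta=d^{-7}$, and take $\chi(y)=(-1)^{y_i}$ in (4.3). In the notation of Lemma 7.1, $Y_B(f)$ is then the average of $m(x)$ over the $4^d$ unit cubes in $B$. Let

$$q(y,y')=\max\{\min(y,y'),\,\min(-y,-y')\}.$$

This function is $1$-Lipschitz for the maximum norm, and $q(y,y')\ge|y|-|y-y'|$.

A *bond* is a pair $B,B'$ of cells sharing a face. Call it *bad* if $q(Y_B,Y_{B'})<2\delta$, where both averages are evaluated at $\Delta1_\eta$, and *good* otherwise. Across a good bond, the two averages have the same sign and have absolute value at least $2\delta$.

*Step 1: bad bonds on the torus.* According to direction and parity, the bonds fall into $2d$ classes. The boxes $B\cup B'$ in one class tile the torus. Fix a class, and let $G(f)$ be the average over its bonds of

$$\tfrac12\big(4\delta-q(Y_B(f),Y_{B'}(f))\big)_+.$$

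Then $G$ is admissible. If every bond of the class is bad, then $G(\Delta1_\eta)\ge\delta$.

Let $0\le f\le e\zeta$. For any unit cube $x+\{0,1\}^d$ in $B$,

$$(4\delta-q(Y_B,Y_{B'}))_+\le(4\delta-|m(x)|)_++|m(x)-Y_B|+|Y_B-Y_{B'}|,$$

where the averages are now evaluated at $f$. We average this over $x$ and over the bonds of the class.

By Theorem 5.3, the first term is at most $4\delta d^{19}\mathcal E(f^x)$. For the second, compare $m$ at two independent uniform unit cubes of $B$, changing one coordinate at a time. Every intermediate position is uniform, so Lemma 7.1 bounds the average by $Cd\,\mathcal E(f)^{1/2}$. The same lemma bounds the average of the third term by $C\mathcal E(f)^{1/2}$. Thus

$$G(f)\le Cd^{12}\mathcal E(f)+Cd\,\mathcal E(f)^{1/2}.$$

Take $H=d^{-13}G$. For large $d$, this gives $H(f)-\mathcal E(f)\le Cd^{-24}$. By (4.4) and Markov's inequality,

$$P_L(\text{all bonds of the class are bad})\le e^{-N(d^{-20}-Cd^{-24}-C\tau)}\le e^{-Nd^{-20}/2}.$$

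A class contains $\frac12N(3/4)^d$ bonds. Reflections in the faces of cells preserve $\chi$ and permute the weights $w_B$, so (2.5) applies to the bad events. Any set $S$ of bonds has at least $|S|/(2d)$ members in one class. Hence

$$P_L(\text{all bonds of }S\text{ are bad})\le\varepsilon^{|S|},\qquad\varepsilon=\exp\big(-\tfrac12d^{-21}(4/3)^d\big). \tag{7.13}$$

*Step 2: infinite volume.* We show that (7.13) also holds for every even Gibbs measure $\mu$. Chessboard estimates were extended to periodic Gibbs measures in [8]; a short direct argument suffices here.

Fix a finite set $S$ of bonds, and let $\alpha$ be the $\mu$-probability that all of them are bad. Place $n$ disjoint translates of $S$, by vectors in $(4\mathbb Z)^d$, inside $V$, with $n$ of order $L^d$. Let $R$ count the translates that are entirely bad. For $r>0$, expanding a product of indicators and using (7.13) gives

$$E_L(1+r)^R\le(1+r\varepsilon^{|S|})^n.$$

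By Jensen's inequality, $E_\mu(1+r)^R\ge(1+r)^{n\alpha}$. Apply (2.4) and let $L\to\infty$ to obtain $\alpha\log(1+r)\le\log(1+r\varepsilon^{|S|})$. Letting $r\to0$ gives $\alpha\le\varepsilon^{|S|}$.

*Step 3: the Peierls argument.* The cells and bonds form a copy of the lattice $\mathbb Z^d$. Consider two cells in a common two-dimensional coordinate plane. If no path of good bonds in this plane joins them, then they are separated by a dual circuit, or by an infinite dual path, that crosses only bad bonds. By Step 2, such an infinite path almost surely does not exist. Such a circuit surrounds one of the two cells with probability at most $2\sum_{n\ge4}n(3\varepsilon)^n\le2\varepsilon$.

Changing one coordinate at a time, we see that any two distinct cells are joined by good bonds with probability at least $1-2d\varepsilon$. On that event $Y_BY_{B'}\ge4\delta^2$. Since $|Y_B|\le3^d$ always holds, for large $d$ we have

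$$E_\mu Y_BY_{B'}\ge4\delta^2-2d\varepsilon(4\delta^2+9^d)\ge\delta^2.$$

If $\mu$ is ergodic, the average of $Y_B$ over a growing box of cells converges almost surely, and boundedly, to $M_i(\mu)$. Hence $M_i(\mu)^2\ge\delta^2$.

Finally, translation by $e_j$ reverses the sign of $M_j$ and preserves the other components. This gives the assertion about the $2^d$ translates. ∎

**Proof of Theorem 6.1.** By Theorem 4.1, $p_d+\phi_d\to0$. So we must identify $-\lim\phi_d$ with the supremum in (6.1).

For bounded continuous $g\ge0$, use the test function $g(d^{-1/2}\sum_is_i)$. By the two-dimensional central limit theorem, its value of $-\Phi$ converges to the expectation in (6.1). Bounded measurable $g$ follow by approximation. Thus $-\lim\phi_d$ is at least the supremum.

Conversely, let $f$ be a minimizer on $\Omega_d$. Since $\phi_d$ converges, Theorem 5.2 gives $\max_i\|D_if\|_2\to0$. Fix $n$, and write

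$$f=\frac\zeta n\sum_{k=1}^nh_k,\qquad h_k=\min\{1,(nf/\zeta-k+1)_+\}.$$

Then $|D_ih_k|\le(n/\zeta)|D_if|$. Define

$$g(x)=\frac\zeta n\sum_{k=1}^n1\{x\ge x_{\langle h_k\rangle}\}.$$

Applying (2.3) to each pair $h_k,h_l$ gives $\langle f,Tf\rangle\ge Eg(X)g(X')-o(1)$ as $d\to\infty$.

The variable $g(X)$ has the law of $f$ at a uniform point, rounded randomly and without bias to an adjacent multiple of $\zeta/n$. The function $r\log(r/\zeta)-r$ is uniformly continuous on $[0,\zeta]$. So its means under $f$ and under $g(X)$ differ by an amount that tends to zero as $n\to\infty$, uniformly in $d$. Let $d\to\infty$ and then $n\to\infty$. This proves (6.1).

Theorem 5.1 gives $p=\rho+\rho^2/2$ for $\zeta\le\zeta_c$, and $p\ge-\phi_1>\rho+\rho^2/2$ for $\zeta>\zeta_c$. Since $\rho$ is analytic in $\zeta$, the function $p$ is not analytic at $\zeta_c$.

For $\zeta_c<\zeta\le2\zeta_c$, use a minimizer at $\zeta$ as a test function at $\zeta_c$. The last assertion of Theorem 5.1 then gives

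$$p(\zeta)-p(\zeta_c)\le\big(3+C(\zeta-\zeta_c)^{1/2}\big)\log(\zeta/\zeta_c).$$

On the other hand $p\ge\rho+\rho^2/2$, with equality for $\zeta\le\zeta_c$, and this lower bound has derivative $3/\zeta_c$ at $\zeta_c$. Hence $p$ is differentiable at $\zeta_c$. ∎
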